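\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=25mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Tr}{\operatorname{Tr}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\ii}{\mathrm i}
\newcommand{\ee}{\mathrm e}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\one}{\mathbf 1}
\newcommand{\bw}{\mathbf w}
\newcommand{\be}{\mathbf e}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
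\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
\allowdisplaybreaks

\title[The exact error in the Tracy--Widom approximation]{The exact error in the Tracy--Widom approximation for the largest eigenvalue of Wigner matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the order of magnitude and the leading term of the error in the Tracy--Widom approximation for the largest eigenvalue of a real symmetric or complex Hermitian Wigner matrix. The result holds for every entry distribution satisfying the Lee--Yin condition, which is necessary for convergence. Each entry $h_e$ displaces the largest eigenvalue by an explicit amount $J_e$, and the error after optimal centering is bounded above and below by constant multiples of $\sum_e\E J_e^2$. The leading term is a mixture, of L\'evy--Khintchine type, of the critical laws of the Baik--Ben Arous--P\'ech\'e transition. No higher moments, smoothness or regularity of the tails are assumed.
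\end{abstract}

\maketitle

\section{Introduction and main results}

This paper is concerned with the size of the error in the edge universality of Wigner matrices. If $H$ is a real symmetric ($\beta=1$) or complex Hermitian ($\beta=2$) Wigner matrix of size $N$ with largest eigenvalue $\lambda_N$, then
\begin{equation}\label{limit}
\P\big(N^{2/3}(\lambda_N-2)\le r\big)\longrightarrow F(r),\qquad r\in\R,
\end{equation}
where $F=\mathrm{TW}_\beta$ is the Tracy--Widom distribution function \cite{TW1,TW2}. This was established in increasing generality in \cite{So,TV,EYY}. Lee and Yin \cite{LY} showed that, for off-diagonal entries distributed as $X/\sqrt N$, it holds if and only if
\begin{equation}\label{LYc}
\lim_{s\to\infty}s^4\,\P(|X|>s)=0 .
\end{equation}
Kwak \cite{Kw} recently obtained an operator version of \eqref{limit} under \eqref{LYc}, without a rate.

For the Gaussian ensembles the rate of convergence is $O(N^{-2/3})$ after suitable centering \cite{JM}. For entries with moments of all orders, Bourgade \cite{Bou} proved the bound $N^{-2/9+\omega}$, and Schnelli and Xu \cite{SX} improved it to $N^{-1/3+\omega}$. Their method was extended to generalized Wigner matrices in \cite{SX2} and to sparse matrices in \cite{BSX}. These results are upper bounds, and they concern light tails.

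We compute the error itself, in the whole range \eqref{LYc}. Theorem~\ref{thm:order} gives its order as an explicit functional $\delta_N$ of the entry laws, and Theorem~\ref{thm:lead} gives the error up to $o(\delta_N)$. These are the counterparts of the two-sided estimates and of the leading term for the central limit theorem under a finite variance, as presented by Hall \cite{Hall}. In general $\delta_N$ is governed neither by the moments of $X$ nor by the probability of an outlier. Entries slightly below the threshold of the Baik--Ben Arous--P\'ech\'e transition \cite{BBP} can dominate both.

\subsection{Setup and main results}
We write $e=(a,b)$, $a\le b$, for the positions in $H=(h_{ab})$, and we put
\[
\theta_e:=|h_{ab}|\quad(a<b),\qquad \theta_e:=h_{aa}\quad(a=b),\qquad w_e:=N^{1/3}(1-\theta_e).
\]

\begin{assumption}\label{ass}
The entries $h_e$ are independent and centered, and for some constant $K$ the following holds.
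\begin{enumerate}
\item[(a)] $\E h_{aa}^2\le K/N$. For $a<b$ we have $\E|h_{ab}|^2=1/N$, and $\E h_{ab}^2=0$ if $\beta=2$.
\item[(b)] $\P(\sqrt N|h_{ab}|>s)\le Ks^{-4}$ for $a<b$ and $s>0$.
\item[(c)] $\sum_e\P(\theta_e>1/2)\to0$ as $N\to\infty$.
\end{enumerate}
\end{assumption}

The laws may depend on $e$ and $N$, and all matrices considered in \cite{SX} are included. If the off-diagonal and the diagonal entries of $\sqrt NH$ have two fixed laws satisfying (a), then (b) and (c) together are equivalent to \eqref{LYc}.

The \emph{displacement} $J_e=J_e(h_e)$ is defined to be $1$ if $\theta_e\ge1$, and otherwise
\[
J_e:=\min\Big\{1,\;N^{-1/3}\frac{2\theta_e^2}{1-\theta_e^2}\Big\}\quad(a<b),\qquad
J_e:=\min\Big\{1,\;N^{-1/3}\frac{\theta_e}{1-\theta_e}\Big\}\quad(a=b).
\]
The rate and the centering are
\begin{equation}\label{deltaL}
\delta_N:=\sum_e\E J_e^2,\qquad L_N:=1+N^{-2/3}\sum_e\E J_e-\Big(\frac5\beta-\frac12\Big)\frac1N .
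\end{equation}
We will see that $cN^{-2/3}\le\delta_N=o(1)$ and $L_N=2+o(N^{-2/3})$.

We first record the Gaussian input. Let $b_\beta:=1/\beta-1/2$.

\begin{proposition}[Gaussian ensembles]\label{prop:gauss}
There is a function $\cE=\cE_\beta$, bounded and Lipschitz on every half-line $[r_0,\infty)$, such that for the GUE, and for the GOE with $N$ even,
\[
\P\big(N^{2/3}(\lambda_N-2+b_\beta/N)\le r\big)=F(r)+N^{-2/3}\cE(r)+O(N^{-1})
\]
uniformly in $r\ge r_0$. Moreover $\cE(r)/(r^2F'(r))\to1/20$ as $r\to\infty$.
\end{proposition}

For the GUE this goes back to Choup \cite{Ch}, and $\cE=\frac{r^2}{20}F'-\frac3{40}F''$ by \cite[Theorem 2.1]{Bor}. For the GOE we derive it from standard formulas in the Appendix. Our first main result is the following.

\begin{theorem}[Order of the error]\label{thm:order}
Let $H$ satisfy Assumption~\ref{ass}, fix $r_0\in\R$, and put
\[
\Delta_N(L):=\sup_{r\ge r_0}\big|\P\big(N^{2/3}(\lambda_N-L)\le r\big)-F(r)\big| .
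\]
There are constants $c,C>0$ such that, for all large $N$,
\[
c\,\delta_N\le\inf_{L\in\R}\Delta_N(L)\le\Delta_N(L_N)\le C\delta_N .
\]
\end{theorem}

For $w\in\R$ let $F_w$ be the limit law of the largest eigenvalue of a Gaussian matrix with a rank one perturbation of size $1-wN^{-1/3}$; see Section~\ref{sec:gauss}. Define
\[
j(w):=\frac1{\max\{1,w\}},\qquad \cK_w:=\frac{F_w-F+j(w)F'}{j(w)^2},\qquad \cE^\circ:=\cE-\Big(1+\frac3\beta\Big)F''.
\]
The kernel $\cK_w$ is bounded on half-lines $[r_0,\infty)$. It tends to $F''/2$ as $w\to\infty$ and to $F'-F$ as $w\to-\infty$.

\begin{theorem}[Leading term of the error]\label{thm:lead}
Under Assumption~\ref{ass}, uniformly for $r$ in compact sets,
\[
\P\big(N^{2/3}(\lambda_N-L_N)\le r\big)=F(r)+N^{-2/3}\cE^\circ(r)+\sum_e\E\big[J_e^2\,\cK_{w_e}(r)\big]+o(\delta_N).
\]
\end{theorem}

\begin{remark}
Two special cases are easy to read off. Under the hypotheses of \cite{SX} we have $\delta_N\asymp N^{-2/3}$ and $L_N=2+O(1/N)$. Their bound $N^{-1/3+\omega}$ thus becomes $\Delta_N(2)=O(N^{-1/3})$, and $\Delta_N(L_N)\asymp N^{-2/3}$. If instead \eqref{LYc} holds, $\P(|X|>s)$ varies regularly with index in $(-16/3,-4]$, and $\sqrt Nh_{aa}$ is bounded, then $\delta_N=(\frac12+o(1))N^2\P(|X|>\sqrt N)$ and the leading term is $\delta_N(F'-F)$.
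\end{remark}

\begin{remark}
For general laws, no tail probability $N^2\P(|X|>t\sqrt N)$ with fixed $t$ describes the error. Let $0<\alpha<1/3$ and $0<\tau<2\alpha$. Let $X$ consist of a bounded part and of atoms of mass $N_i^{-2-\tau}$ at $\pm(1-N_i^{-\alpha})\sqrt{N_i}$, where $N_i$ grows very fast, and let the diagonal vanish. For $N=N_i$ the error is of exact order $N^{-2/3+2\alpha-\tau}\gg N^{-2/3}$. The tail probability above is negligible for $t\ge1$, and it is of the much larger order $N^{-\tau}$ for $t<1$. If the atoms are placed at $\pm(1-wN_i^{-1/3})\sqrt{N_i}$, the normalized error converges to $\cK_w$. Hence every critical law occurs in the leading term for some fixed $X$.
\end{remark}

As in \cite{SX}, we restrict $r$ to a half-line. We do not treat $N$-dependent laws that violate (b), such as those of sparse matrices.

\subsection{Organization of the paper and outline of proofs}
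Section~\ref{sec:prelim} contains preliminaries. In Section~\ref{sec:main} we condition on the entries larger than $N^{-\epsilon}$, as Lee and Yin \cite{LY} do. We deduce both theorems from a description of the conditional law, Proposition~\ref{prop:cond}. Its proof has three parts.
\begin{enumerate}
\item Section~\ref{sec:small} gives a priori estimates for matrices with small entries by Lindeberg's method \cite{Cha,TV,EYY}. Third moments are removed by reflecting two rows. This is a short form of the argument with unmatched indices in \cite{EYY,SX}.
\item Section~\ref{sec:border} shows that adjoining a few rows at distance $wN^{-1/3}$ from criticality translates the law of the largest eigenvalue, up to an error $w^{-2-c}$. The term of order $w^{-2}$ cancels by a loop equation. To pass from smooth test functions to indicators, we insert a small Gaussian component for each scale separately and integrate by parts. The accompanying bootstrap is in the spirit of Bolthausen \cite{Bol}.
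\item Section~\ref{sec:cond} applies this translation first to each small entry in turn and then to the large entries. Nearly critical entries are transferred to a Gaussian matrix, where the estimates of Section~\ref{sec:border} lose no power of $N$.
\end{enumerate}
Deterministic and random shifts of the edge caused by the entries appeared for sparse matrices in \cite{LS,HLY}.

\emph{Notation.} We fix a small absolute constant $\epsilon>0$ and set $\Gamma:=N^\epsilon$. The only exception is case (II) of Definition~\ref{def:border}. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has probability at most $C_D\Gamma^{-D}$ for every $D$. We write $X\prec Y$ or $X=O_\prec(Y)$ if $\|X/Y\|_{L^p}\le C_p\Gamma^C$ for all $p$. Then $|X|\le\Gamma^{C+1}Y$ w.o.p. Conversely, such a bound implies $X\prec Y$ when $\Gamma=N^\epsilon$ and $|X/Y|\le N^C$.

\emph{Exponents of $\Gamma$ are always absolute constants}, independent of $p$ and $\epsilon$. We choose $\epsilon$ last, so that these finitely many powers are harmless. Other constants may depend on $K$, $\epsilon$ and $r_0$. The number $r_0$ is arbitrary, and we lower it without comment.

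For a self-adjoint matrix $A$ of any size, $x_1(A)\ge x_2(A)\ge\cdots$ are the eigenvalues of $N^{2/3}(A-2)$, and
\[
\xi(A):=x_1(A),\qquad\xi_T(A):=\frac1T\log\sum_j\ee^{Tx_j(A)},\qquad\cG_A(r):=(2+N^{-2/3}r-A)^{-1}.
\]
If the size is at most $N$, then
\begin{equation}\label{soft}
0\le\xi_T-\xi\le T^{-1}\min\{\log N,\;N\ee^{-T(x_1-x_2)}\}.
\end{equation}
The symbol $\partial^\alpha$ denotes a derivative in the real and imaginary parts of the entries, and $A^{e\to x}$ is $A$ with the entry at $e$ set to $x$. The coordinate vectors are $\be_a$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Gaussian ensembles and limit laws}\label{sec:gauss}
For $N-N^{1/4}\le n\le N$, let $W_n$ be the $n\times n$ matrix with density proportional to $\exp(-\beta N\Tr W^2/4)$. For the standard GOE and GUE of size $n$, the variable $n^{2/3}(\lambda_{\max}-2)$ is bounded in every $L^p$ \cite{LR}. By \cite[Theorem 1.1]{BMP}, the empirical Stieltjes transform differs from that of the semicircle law, $m_{sc}(z)$, by at most $C_p/(n\Im z)$ in $L^p$, provided $|\Re z|\le2+\Im z$ and $\Im z>0$ is small. After rescaling, these facts give
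\begin{equation}\label{G1}
\|\xi(W_n)\|_{L^p}+\Big\|\sum_j\frac1{\ii-x_j(W_n)}-N^{1/3}\Big\|_{L^p}\le C_p .
\end{equation}
Proposition~\ref{prop:gauss} gives, for even $n$ and $r\ge r_0$,
\begin{equation}\label{G2}
\P\big(\xi(W_n)+N^{-1/3}(N-n+b_\beta)\le r\big)=F(r)+N^{-2/3}\cE(r)+O(N^{-3/4}).
\end{equation}
By interlacing, for all $n\ge N-N^{1/12}$ and $r\ge r_0$,
\begin{equation}\label{G3}
\P(\xi(W_n)\le r)=F(r)+O(N^{-1/4}).
\end{equation}
We use some standard consequences of the Painlev\'e representation \cite{TW1,TW2}. All derivatives of $F$ are bounded, and $F'>0$. As $r\to\infty$, both $1-F$ and $F'$ equal $\exp(-(2\beta/3+o(1))r^{3/2})$, and $F''/F'=-(\beta+o(1))\sqrt r$.

Bloemendal and Vir\'ag \cite{BV} proved the following. If $N^{1/3}(1-\theta_N)\to w\in\R$, then $\xi(W_N+\theta_N\be_1\be_1^*)$ converges in law to
\begin{equation}\label{var}
-\inf\Big\{w\varphi(0)^2+\int_0^\infty(\varphi'^2+x\varphi^2)\dd x+\frac2{\sqrt\beta}\int_0^\infty\varphi^2\dd B\Big\}.
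\end{equation}
Here $B$ is a Brownian motion, and the infimum is over $\varphi$ with $\|\varphi\|_2=1$ for which the first integral is finite. We denote the distribution function of \eqref{var} by $F_w$. It is continuous in $(w,r)$ and nondecreasing in $w$, and it tends to $0$ as $w\to-\infty$.

For a self-adjoint $k\times k$ matrix $\mathbf u$ put
\[
\cH(\mathbf u):=\begin{pmatrix}1-N^{-1/3}\mathbf u&Y^*\\Y&W_n\end{pmatrix},
\]
where $Y$ is independent of $W_n$ and has independent entries distributed like the off-diagonal entries of $W_n$. The largest eigenvalue is monotone in the corner, and a diagonal Gaussian entry is $o(N^{-1/3})$ in probability. Hence, for $k=1$,
\begin{equation}\label{G4}
\P\big(\xi(\cH(w_N))\le r\big)\to F_w(r)\qquad\text{whenever }w_N\to w\in[-\infty,\infty),
\end{equation}
with $F_{-\infty}:=0$.

\subsection{Truncation and the local law}
A \emph{cut} entry is an entry satisfying Assumption~\ref{ass}(a),(b), conditioned on $|h_e|\le1/\Gamma$. We take $K$ so large that Gaussian entries satisfy (a),(b). When $\Gamma=N^\epsilon$, cutting Gaussian entries changes their law by an exponentially small amount, and we do so tacitly.

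\begin{definition}
The class $\cW=\cW(K')$ consists of the self-adjoint matrices of size $n\in[N-K'\Gamma^5,N]$ with independent entries such that $|h_e|\le K'/\Gamma$, $|\E h_{aa}|+\E h_{aa}^2\le K'\Gamma/N$, and
\[
|\E h_{ab}|+\big|\E|h_{ab}|^2-N^{-1}\big|+\one_{\beta=2}|\E h_{ab}^2|+\E|h_{ab}|^4\le K'\Gamma^3N^{-2}\qquad(a<b).
\]
A \emph{pinned} matrix is obtained from a member of $\cW$ by replacing at most three entries, possibly none, by deterministic values of modulus at most $K'/\Gamma$.
\end{definition}

Cut entries satisfy these bounds for a suitable $K'$, and $\E|h_{ab}|^3\prec N^{-3/2}$ throughout $\cW$. We allow $K'$ to increase a bounded number of times.

\begin{lemma}\label{lem:trunc}
Let $N^{-1/4}\le y\le1/\Gamma$. The law of an off-diagonal cut entry is within $CN^{-2}y^{-4}$, in total variation, of the law of a variable $\hat h$ with $|\hat h|\le y$ and $\E|\hat h|^4\le CN^{-2}\log N$, whose moments of order one and two are exactly the Gaussian ones. We call $\hat h$ a \emph{$y$-truncated} entry.
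\end{lemma}

\begin{proof}
Let $h$ be the entry before conditioning. Let $\mathcal A$ be the union of $\{|h|>y\}$ and an independent event of probability $C_1N^{-2}y^{-4}$. By (b), $\E[|h|^2\mid\mathcal A]\le2Ky^2/C_1+1/N\le y^2/9$ if $C_1$ and $N$ are large. On $\mathcal A$ replace $h\in\R^\beta$ by $\mu+\Sigma^{1/2}\varsigma$, where $\mu$ and $\Sigma$ are the conditional mean and covariance and $\varsigma$ is a vector of independent signs. The result has the required properties. Finally, the cut law is within $KN^{-2}\Gamma^4$ of the law of $h$.
\end{proof}

Let $X$, $X'$ be independent vectors with independent centered components of variance $O(1/N)$ and modulus $O(y)$. Let $A$ be deterministic with $|A_{ij}|\le1$ and $N^{-1}\sum_j(|A_{ij}|^2+|A_{ji}|^2)\le\varrho^2$ for all $i$. The linear and bilinear bounds of \cite[Section 3]{HKM}, with decoupling and with Rosenthal's inequality for the diagonal part, give
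\begin{equation}\label{lde}
\begin{gathered}
\|(AX)_i\|_{L^p}\le C_p(\varrho+y),\qquad\|X^*AX'\|_{L^p}\le C_p(\varrho+y^2),\\
\|X^*AX-\E X^*AX\|_{L^p}\le C_p\Big(\varrho+y^2+\Big(\sum_i\E|X_i|^4\Big)^{1/2}\Big).
\end{gathered}
\end{equation}
The next lemma is the weak local law of \cite{EKYY,HKM}. We recall the argument because our moments are only approximate.

\begin{lemma}\label{lem:ll}
Let $M$ be pinned and $G(z):=(M-z)^{-1}$. Then w.o.p.\ $\|M\|\le\log N$, and $\max_{a,b}|G_{ab}(z)|\le3$ for all $|\Re z|\le\log N$ and $\Gamma/N\le\Im z\le1$.
\end{lemma}

\begin{proof}
The first claim is the matrix Bernstein inequality \cite{Tr}. By the resolvent identity, it suffices to prove the second for $M\in\cW$ with the bound $2$. Let $\Lambda:=\max|G_{ab}-m_{sc}\delta_{ab}|$ and $m_N:=N^{-1}\Tr G$.

Suppose that $\Im z=1$ or $\Lambda\le\Gamma^{-1/10}$. Then the resolvent $G^{(a)}_{ij}=G_{ij}-G_{ia}G_{aj}/G_{aa}$ of each minor has bounded entries. By the Ward identity, \eqref{lde} applies to it with $\varrho=O(\Gamma^{-1/2})$. The mean of the off-diagonal part of a row has norm $O(\Gamma^3N^{-3/2})$ and is negligible. Schur's formula therefore gives, w.o.p.,
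\[
G_{ab}=O(\Gamma^{-1/3})\quad(a\ne b),\qquad1/G_{aa}=-z-m_N+O(\Gamma^{-1/3}).
\]
Hence $(m_N-m_{sc})(m_N-1/m_{sc})=O(\Gamma^{-1/3})$. The second factor has modulus at least $1$ when $\Im z=1$, and the distance $|z^2-4|^{1/2}$ between the two roots is monotone in $\Im z$. Lowering $\Im z$ along a grid of mesh $N^{-3}$, we obtain at each step $m_N-m_{sc}=O(\Gamma^{-1/6})$ and then $\Lambda=O(\Gamma^{-1/6})$. Since $G$ is $N^2$-Lipschitz, the bound extends to all $z$.
\end{proof}

\subsection{Smooth approximations}
A function $f$ has \emph{scale $s$} if $\|f^{(l)}\|_\infty\le C_ls^l$ for all $l\ge0$. Let $m:=1200$. Fix an even $\kappa\in C_c^\infty(-1,1)$ with integral $1$ whose moments of order $1,\dots,m$ vanish. Put $\kappa_s(x):=s\kappa(sx)$ and
\[
f_{s,r}(x):=\int_{-\infty}^{r-x}\kappa_s(t)\dd t .
\]
If a random variable has distribution function $\mathsf F$, the expectation of $f_{s,r}$ is $\mathsf F*\kappa_s(r)$. The difference $f_{2s,r}-f_{s,r}$ is supported in $|x-r|\le1/s$, and its moments of order $0,\dots,m-1$ vanish. Therefore
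\begin{equation}\label{prim}
f_{2s,r}-f_{s,r}=\Psi^{(m)}\qquad\text{with}\qquad\|\Psi^{(m-l)}\|_\infty\le Cs^{-l}\quad(0\le l\le m).
\end{equation}

\begin{lemma}\label{lem:der}
Let $\Lambda\ge1$, $1\le T\le\Lambda/\varepsilon$, $0<r_1-\xi(A)\le\Lambda$, and $\cG:=\cG_A(r_1)$. Suppose that $\cG_{aa}\le\Lambda$ and $N^{-2/3}\|\cG\be_a\|^2\le\varepsilon$ for all indices $a$ occurring in $\partial^\alpha$, where $|\alpha|=l\ge1$. Then $|\partial^\alpha\xi_T(A)|\le C_l\Lambda^{C_l}\varepsilon$.
\end{lemma}

\begin{proof}
Let $\Xi:=\sum_j\ee^{Tx_j}$, and let $\mathcal C$ be the boundary of the $1/T$-neighborhood of $(-\infty,x_1]$. Cauchy's formula and an integration by parts give
\[
\partial^\alpha\Xi=\frac T{2\pi\ii}\int_{\mathcal C}\ee^{T\zeta}P_\alpha(\cG_A(\zeta))\dd\zeta ,
\]
where $P_\alpha$ is a homogeneous polynomial of degree $l$ in the entries with the given indices. On $\mathcal C$ we have $(r_1-x_j)/|\zeta-x_j|\le1+T|r_1-\zeta|$. The spectral decomposition and the Cauchy--Schwarz inequality then give
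\[
|\cG_A(\zeta)_{ab}-\cG_{ab}|\le T\varepsilon(1+|r_1-\zeta|)^2 .
\]
Since $\int_{\mathcal C}\ee^{T\zeta}\dd\zeta=0$, we may subtract $P_\alpha(\cG)$ in the integrand. This yields $|\partial^\alpha\Xi|\le C_l\Lambda^{C_l}T\varepsilon\,\ee^{Tx_1}$. Finally, $\Xi\ge\ee^{Tx_1}$, and $\partial^\alpha\log\Xi$ is a polynomial without constant term in the ratios $\partial^{\alpha'}\Xi/\Xi$.
\end{proof}

In particular, for $1\le T\le N$, each derivative of $\xi_T$ is deterministically bounded by a power of $N$.

\section{Proofs of Theorems \ref{thm:order} and \ref{thm:lead}}\label{sec:main}

Put $\mu_N:=N^{2/3}(L_N-2)$ and $\xi_*:=\xi(H)-\mu_N$. Let $\cB:=\{e:|h_e|>1/\Gamma\}$, and let $\cF$ be generated by $\cB$ and the entries in $\cB$. Let $\Omega$ be the event that $|\cB|\le\Gamma^5$ and no two positions of $\cB$ share an index. We have $\P(e\in\cB)\le K\Gamma^4N^{-2}$ off the diagonal and $\P(e\in\cB)\le K\Gamma^2/N$ on it. A union bound and Chernoff's bound give $\P(\Omega^c)\prec1/N$. Define
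\begin{gather*}
k:=\#\{e:\theta_e>1/2\},\qquad w:=\min\big\{N^{1/3}/2,\;\min_ew_e\big\},\qquad Z:=\sum_e\big(J_e\one_{e\in\cB}-\E J_e\one_{e\in\cB}\big),\\
v:=\sum_e\E J_e^2\one_{e\notin\cB},\qquad\widetilde F:=F+N^{-2/3}\cE^\circ+\tfrac12vF''.
\end{gather*}
In $\widetilde F$ we continue $\cE^\circ$ by a constant to the left of $r_0-10$, so that it is bounded and Lipschitz on $\R$.

We collect some elementary facts. If $\theta_e\le1/2$, then $|J_e|\le N^{-1/3}$. If $\theta_e>1/2$, then $j(w_e)/3\le J_e\le j(w_e)$ and $J_e=j(w_e)+O(N^{-1/3})$. By (a) and (b), $\E J_e\ge N^{-4/3}$ off the diagonal, and $\sum_e\E J_e\one_{e\notin\cB}=N^{2/3}+O_\prec(N^{-1/3})$. With (c) we obtain
\begin{gather}
cN^{-2/3}\le\delta_N=o(1),\qquad v+\E Z^2\le\delta_N,\qquad v\prec N^{-2/3},\qquad\mu_N=o(1),\notag\\
\mu_N+Z=\sum_{\theta_e>1/2}j(w_e)+O(\Gamma^CN^{-1/3})\qquad\text{on }\Omega.\label{muZ}
\end{gather}
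The variable $k$ is a sum of independent indicators with bounded mean. On $\{k\ge1\}$ we have $j(w)^2\le9\sum_eJ_e^2$, and removing $e$ from the count changes $k$ by at most one. Hence, for every $p$,
\begin{equation}\label{kw}
\E\big[(1+k)^pj(w)^2\big]\le C_p\delta_N .
\end{equation}
The next two statements are proved in Section~\ref{sec:cond}. We set $c_0:=1/250$.

\begin{proposition}\label{prop:cond}
The following holds on $\Omega$.
\begin{enumerate}
\item[(i)] $\sup_{r\ge r_0}|\P(\xi_*\le r\mid\cF)-\widetilde F(r-Z)|\le C(1+k)^{3/\epsilon}j(w)^{2+c_0}$.
\item[(ii)] Fix $w_0$. Then $\P(\xi_*\le r\mid\cF)=F_w(r)+o(1)$, uniformly on $\{k=1,\,w<w_0\}$ and for $r$ in compact sets.
\end{enumerate}
\end{proposition}

Fix a smooth nondecreasing function $\chi$ that equals $0$ on $(-\infty,0]$ and $1$ on $[1,\infty)$. Put $I_r(g):=-\int\chi'(x-r)g(x)\dd x$.

\begin{lemma}\label{lem:K}
For $w\ge1$ we have $\sup_{r\ge r_0}|\cK_w-F''/2|\le Cw^{-c_0}$. For all $w\in\R$ and $r\ge1$,
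\begin{equation}\label{K1}
I_r(\cK_w)\ge-C\exp(-0.6\beta r^{3/2}).
\end{equation}
For every $w_0$, all sufficiently large $r$ and all $w\le w_0$,
\begin{equation}\label{K2}
I_r(\cK_w)\ge\exp(-0.55\beta r^{3/2}).
\end{equation}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:lead}]
Let $\rho(y):=F(r-y)-F(r)+yF'(r)$. Write $Z=\sum_eZ_e$ as in its definition, and add the independent centered terms one at a time. If $Z'$ is the sum of the terms preceding $Z_e$, the increment of $\E F(r-Z)$ is
\[
\E\big[F(r-Z'-Z_e)-F(r-Z')+Z_eF'(r-Z')\big]=\E\rho(Z_e)+O\big(\delta_N^{1/2}\,\E Z_e^2\big).
\]
Since $|\rho'(y)|\le C|y|$, replacing $Z_e$ by $J_e\one_{e\in\cB}$ costs $O(\P(e\in\cB)\E J_e^2)$. For $e\notin\cB$ we have $\rho(J_e)=J_e^2(F''/2+o(1))$. Therefore
\begin{equation}\label{EF}
\E\widetilde F(r-Z)=F(r)+N^{-2/3}\cE^\circ(r)+\sum_e\E\rho(J_e)+o(\delta_N).
\end{equation}

Fix $w_0\ge1$. Then $\sum_e\P(w_e<w_0)\le9w_0^2\delta_N$. Given that $w_e<w_0$, we have $k=1$ with probability $1-o(1)$ by (c). In that case $Z=J_e+o(1)$ on $\Omega$ by \eqref{muZ}. We use Proposition~\ref{prop:cond}(ii) on $\{w<w_0\}$, and part (i) with \eqref{kw} on the complement. This gives
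\[
\P(\xi_*\le r)=\E\widetilde F(r-Z)+\sum_e\E\big[F_{w_e}(r)-F(r-J_e);\,w_e<w_0\big]+O(w_0^{-c_0}\delta_N)+o(\delta_N).
\]
If $w_e<w_0$, then $\rho(J_e)+F_{w_e}(r)-F(r-J_e)=J_e^2\cK_{w_e}(r)+o(1)$. If $w_e\ge w_0$, then $|J_e|\le1/w_0$ for large $N$, and Lemma~\ref{lem:K} gives $\rho(J_e)=J_e^2(\cK_{w_e}(r)+O(w_0^{-c_0}))$. Insert \eqref{EF}, and let first $N$ and then $w_0$ tend to infinity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:order}]
By Proposition~\ref{prop:cond}(i) and \eqref{kw}, uniformly in $r\ge r_0$,
\[
\P(\xi_*\le r)=\E F(r-Z)+O(\delta_N)=F(r)+O(\delta_N).
\]
This is the upper bound.

Suppose that the lower bound fails. Along a subsequence there are then numbers $a_N$ with $\P(\xi_*\le r+a_N)=F(r)+o(\delta_N)$ for $r\ge r_0$. The upper bound on $[r_0-1,\infty)$ and $F'>0$ force $a_N=O(\delta_N)$. Theorem~\ref{thm:lead} now gives
\begin{equation}\label{cancel}
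\sum_e\E\big[J_e^2\cK_{w_e}\big]+N^{-2/3}\cE^\circ+a_NF'=o(\delta_N)
\end{equation}
locally uniformly on $[r_0+1,\infty)$.

Fix $w_0$ and apply $I_r$ with $r$ large. Both $I_r(\cE^\circ)$ and $I_r(F')$ are $O(\exp(-0.6\beta r^{3/2}))$. By \eqref{K1} and \eqref{K2},
\[
\limsup_N\frac1{\delta_N}\sum_e\E\big[J_e^2;\,w_e\le w_0\big]\le C\exp(-0.05\beta r^{3/2}).
\]
Since $r$ is arbitrary, the left side vanishes for every $w_0$. By Lemma~\ref{lem:K}, the sum in \eqref{cancel} is therefore $\delta_N(F''/2+o(1))$. Passing to a further subsequence, we find constants with $F''/2+\alpha\cE^\circ+\alpha'F'=0$ on a half-line. As $r\to\infty$, the ratio $\cE^\circ/F'$ grows like $r^2$ and $|F''/F'|$ grows like $\sqrt r$. This is a contradiction.
\end{proof}

\section{A special case: matrices with small entries}\label{sec:small}

\subsection{A comparison lemma}
Let $\Phi$ be a smooth function of an $n\times n$ matrix that depends only on its spectrum. Put
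\[
\|\Phi\|_*:=\sup\big\{\E|\partial^\alpha\Phi(M)|:\ 1\le|\alpha|\le9,\ M\text{ pinned}\big\}.
\]
Let $\mathcal L:=\frac12\sum(\sigma_h^2\partial_h^2-h\partial_h)$ be the Ornstein--Uhlenbeck generator. The sum is over the real coordinates $h$ of the matrix, and $\sigma_h^2$ is the variance of $h$ in $W_n$.

\begin{lemma}\label{lem:comp}
Let $M,M'\in\cW$ have size $n$, and let $\phi_e(x):=\E\Phi(M^{e\to x})$. Then $|\nabla^3\phi_e(0)|\prec N^{-1}\|\Phi\|_*$ for off-diagonal $e$. Moreover
\[
|\E\Phi(M)-\E\Phi(M')|\prec\|\Phi\|_*,\qquad|\E\mathcal L\Phi(M)|\prec N^{1/2}\|\Phi\|_* .
\]
\end{lemma}

\begin{proof}
Let $e=(a,b)$, and let $Q$ be a third derivative of $\Phi$ in $h_e$, taken at $h_e=0$. Conjugation by a diagonal sign matrix shows that $Q$ is odd in $(h_{ac})_{c\ne a,b}$. It is likewise odd in $(h_{bc})_{c\ne a,b}$. Let $\nu_a,\nu_b$ be the laws of these two vectors and $\check\nu_a,\check\nu_b$ their reflections. Then
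\[
\E Q=\tfrac14\,\E\iint Q\dd(\nu_a-\check\nu_a)\dd(\nu_b-\check\nu_b).
\]
We telescope both differences entry by entry. This produces at most $N^2$ terms, and all intermediate laws belong to $\cW$. For an off-diagonal entry $h$ and a smooth function $q$,
\[
|\E q(h)-\E q(-h)|\le2|\E h||\nabla q(0)|+C\,\E|h|^3\sup|\nabla^3q|\prec N^{-3/2}\sup\big(|\nabla q|+|\nabla^3q|\big),
\]
with suprema over $|x|\le K'/\Gamma$. Using this twice, we bound each term by $O_\prec(N^{-3}\|\Phi\|_*)$. This proves the first claim.

For the second claim, exchange the entries one at a time. Off the diagonal, expand $\phi_e$ with a remainder of order four. The terms of order one, two and four are $O_\prec(N^{-2}\|\Phi\|_*)$ by the definition of $\cW$, and so is the term of order three by the first claim. On the diagonal, a remainder of order two gives $O_\prec(N^{-1}\|\Phi\|_*)$.

For the last claim, expand $\sigma_h^2\partial_h^2\phi_e-h\partial_h\phi_e$ at $0$. The terms containing $\nabla^2\phi_e(0)$ cancel up to the errors in the second moments. Thus an off-diagonal position contributes $O_\prec(N^{-3/2}\|\Phi\|_*)$, and a diagonal one contributes $O_\prec(N^{-1}\|\Phi\|_*)$.
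\end{proof}

\subsection{Rigidity and level repulsion}
We write $x_j=x_j(M)$ and $\gamma:=x_1-x_2$, and we denote the normalized eigenvectors of $M$ by $u_j$.

\begin{lemma}\label{lem:rig}
For pinned $M$,
\begin{equation}\label{rig}
x_1\prec1,\qquad\sum_j\frac1{(x_1+2-x_j)^2}\prec1,\qquad\sum_j\frac1{x_1+2-x_j}-N^{1/3}\prec1 .
\end{equation}
Moreover $\max_j\|u_j\|_\infty^2\prec1/N$. If $N^{-1/3}\le\ell\le1$ and $x_1+\ell\le r\prec1$, then
\begin{equation}\label{res}
\cG_M(r)_{ab}\prec1,\qquad\|\cG_M(r)\be_a\|^2\prec N^{1/3}\ell^{-2}.
\end{equation}
Finally, $\partial^\alpha\xi_T(M)\prec N^{-1/3}$ for $1\le T\le N^{1/3}$ and $1\le|\alpha|\le124$.
\end{lemma}

\begin{proof}
The bound on $u_j$ follows from Lemma~\ref{lem:ll} with $\Im z=\Gamma/N$.

Let $X$ be $\xi_1$, or the real or imaginary part of $\sum_j(\ii-x_j)^{-1}-N^{1/3}$. We claim that $\partial^\alpha X\prec1$ for $1\le|\alpha|\le9$ at all pinned matrices. For $\xi_1$, use Lemma~\ref{lem:der} with $r_1=x_1+1$. Its hypotheses hold with $\Lambda,\varepsilon=O(1)$ by Lemma~\ref{lem:ll} at $z=\lambda_{\max}+\ii N^{-2/3}$. In the other two cases, each term of a derivative is $N^{-2/3}(G^2)_{ab}$ times entries of $G=G(2+\ii N^{-2/3})$, and the Ward identity applies.

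In particular, pinning changes $X$ by $O_\prec(1)$. Let $\mathsf m$ be the supremum of $\|X\|_{L^{2p}}$ over $\cW$, where $p\ge5$. Lemma~\ref{lem:comp} for $\Phi=X^{2p}$, together with \eqref{G1} and H\"older's inequality, gives
\[
\mathsf m^{2p}\le C_p\Gamma^{2p}+C_p\sum_{l=1}^9\Gamma^{Cl}(\mathsf m+\Gamma^C)^{2p-l}.
\]
Hence $X\prec1$. This includes $\sum_j(1+x_j^2)^{-1}\prec1$, and \eqref{rig} follows by moving the spectral parameter from $\ii$ to $x_1+2$. The spectral decomposition then gives \eqref{res}, and Lemma~\ref{lem:der} gives the last claim.
\end{proof}

\begin{lemma}\label{lem:rep}
For pinned $M$, $r\in\R$ and $\ell\ge N^{-1/4}$,
\begin{equation}\label{rep}
\P\big(x_1,x_2\in[r-\ell,r+\ell]\big)\prec\ell^3,\qquad\P(\gamma\le\ell)\prec\ell^2 .
\end{equation}
For $M=W_n$, the bounds \eqref{rig} and \eqref{rep} hold with any $\Gamma\ge2$ in place of $N^\epsilon$, the latter for $\ell\ge\Gamma^{-1/\epsilon}$.
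\end{lemma}

\begin{proof}
We may assume $\ell\le1$. The second bound in \eqref{rep} follows from the first by a union bound, since $x_1\prec1$.

Let $M=W_n$. Then \eqref{rig} follows from \eqref{G1} for any $\Gamma$. Given $x_3,\dots,x_n$, the pair $x_1>x_2>x_3$ has density proportional to $\gamma^\beta\ee^{U(x_1)+U(x_2)}$, where
\[
U'(x)=\beta\Big(\sum_{j\ge3}\frac1{x-x_j}-N^{1/3}-\tfrac12N^{-1/3}x\Big)
\]
is decreasing. By \eqref{rig}, up to probability $C_D\Gamma^{-D}$ we need only consider $x_3,\dots,x_n$ with $x_3<r+\ell$ and $U'(r+2)\ge-\Lambda$, where $\Lambda=\Gamma^C$. We may also assume $\Lambda\ell\le1/20$. Translate the event by the vectors of $(3\ell\mathbb Z)^2$ that lie in $[\frac2{3\Lambda},\frac1\Lambda]\times[0,\frac1{3\Lambda}]$. There are at least $c(\Lambda\ell)^{-2}$ translates. They are disjoint, and each multiplies the density by at least $c(\Lambda\ell)^{-1}$. Hence the conditional probability is at most $C(\Lambda\ell)^3$.

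For general $M$, let $\pi(\ell)$ be the supremum of the first probability in \eqref{rep} over $r$ and over all pinned matrices. Put $T:=1/\ell$, $p_j:=\ee^{T(x_j-\xi_T)}$, and
\[
\mathsf d:=T(\xi_T-\xi_{2T})=-\tfrac12\log\sum_jp_j^2 .
\]
On the event in question, $\mathsf d\ge\frac12\log(1+\ee^{-2})>1/20$ and $T|\xi_T-r|\le1+\log N$. Undoing the pinning changes these two quantities by $O_\prec(N^{-1/12})$. Let $\Phi\in[0,1]$ be a smooth function of them that equals $1$ if $\mathsf d\ge1/50$ and $T|\xi_T-r|\le2\log N$, and that vanishes unless $\mathsf d\ge1/100$ and $T|\xi_T-r|\le3\log N$.

By \eqref{soft}, on the support of $\Phi$ both $x_1$ and $x_2$ are within $6\ell\log N$ of $r$. The derivatives of $\Phi$ are $O_\prec(N^{-1/12})$. Lemma~\ref{lem:comp} gives
\[
\pi(\ell)\prec\ell^3+N^{-1/12}\pi(6\ell\log N).
\]
This is trivially true for $\ell>1$ as well. Nine iterations finish the proof.
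\end{proof}

\section{Bordered matrices}\label{sec:border}

\begin{definition}\label{def:border}
A \emph{bordered matrix} with parameter $w\le N^{1/3}$ is a matrix
\[
H=\begin{pmatrix}B&Y^*\\Y&M\end{pmatrix},\qquad\bw:=N^{1/3}(1-B)\ge w,
\]
where $B$ is deterministic of size $0\le R\le\Gamma^6$, the matrix $Y$ has independent entries and is independent of $M$, and one of the following holds.
\begin{enumerate}
\item[(I)] $\Gamma=N^\epsilon$, $w\ge N^{1/300}/2$, $M\in\cW$, and the entries of $Y$ are $y$-truncated with $y^2:=wN^{-13/30}$.
\item[(II)] $\Gamma=w^\epsilon$, $w$ exceeds a large constant, and $H=\cH(\bw)$.
\end{enumerate}
\end{definition}

In both cases $w^\epsilon\le\Gamma\le(2w)^{300\epsilon}$. Throughout this section $T:=w^{3/4}$ and $s_0:=w^{1/100}$, and $x_j,u_j,\gamma$ refer to $M$. The bounds \eqref{rig} hold in both cases, and so does \eqref{rep} for $\ell\ge1/T$.

\begin{proposition}\label{prop:border}
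For a bordered matrix $H$ and a function $f$ of scale $s_0$,
\begin{gather}
\E f(\xi(H))=\E f\big(\xi(M)+\Tr\bw^{-1}\big)+O(w^{-11/5}),\label{shift}\\
\sup_{r\in\R}\big|\P(\xi(H)\le r)-\E f_{s_0,r}(\xi(H))\big|=O(w^{-2-c_0}).\label{smooth}
\end{gather}
\end{proposition}

We will mostly use this in the following form.

\begin{corollary}\label{cor:border}
Let $H$ have the block form above, with $M\in\cW$ and $R\le\Gamma^6$. Suppose that its entries are independent and cut, except for some deterministic entries of $B$. Let $V$ be the matrix formed by the latter, with zeros elsewhere. If $N^{1/3}(1-V)\ge2w$ with $w$ as in (I), then \eqref{shift} and \eqref{smooth} hold with $\bw=N^{1/3}(1-V)$.
\end{corollary}

\begin{proof}
By Lemma~\ref{lem:trunc} we may make $Y$ $y$-truncated, at a cost $O_\prec(N^{-1}y^{-4})=O_\prec(N^{-2/15}w^{-2})$. Since $\E\|B-V\|^2\prec1/N$, the event $N^{1/3}\|B-V\|>w$ has probability $O_\prec(w^{-3})$. On its complement, condition on $B$ and apply Proposition~\ref{prop:border}. Replacing $B$ by $V$ changes $\Tr\bw^{-1}$ by at most $RN^{1/3}\|B-V\|w^{-2}$, whose expectation is $O_\prec(w^{-5/2})$.
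\end{proof}

\subsection{The Schur complement}\label{sec:schur}
In case (I), this subsection applies also to pinned $M$. Put $g_j:=\sqrt NY^*u_j$ and
\begin{equation}\label{Q}
\cQ(r):=N^{1/3}\big(Y^*\cG_M(r)Y-1\big)-N^{-1/3}r=\sum_j\frac{g_jg_j^*}{r-x_j}-N^{1/3}-N^{-1/3}r .
\end{equation}
The Schur complement of the lower block of $2+N^{-2/3}r-H$ is $N^{-1/3}(\bw-\cQ(r))$. In particular,
\begin{equation}\label{crit}
\xi(H)<r\qquad\Longleftrightarrow\qquad x_1<r\ \text{ and }\ \cQ(r)<\bw .
\end{equation}
Let $r_1:=x_1+2$ and $\cG:=\cG_M(r_1)$. Conditionally on $M$, the components of $g_j$ have moments $O_\prec(1)$, by Rosenthal's inequality and delocalization in case (I). By \eqref{rig},
\[
\Theta:=\sum_j\frac{1+|g_j|^2}{(r_1-x_j)^2}\prec1 .
\]
We also have
\begin{equation}\label{Qb}
\E\|\cQ(r_1)\|^2\prec1,\qquad\|\cQ(r_1)\|\prec w^{7/10}.
\end{equation}
Indeed, the conditional mean of $\cQ(r_1)$ is $O_\prec(1)$ by \eqref{rig}. In case (II) the terms of the sum in \eqref{Q} are conditionally independent, so $\cQ(r_1)\prec1$. In case (I) each entry has conditional variance $O_\prec(N^{-4/3}\Tr\cG^2)=O_\prec(1)$. Furthermore, \eqref{lde} and \eqref{res} give $\cQ(r_1)\prec1+N^{1/3}y^2\le2w^{7/10}$ and $Y^*\cG\be_a\prec y$.

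Suppose that $r\in[x_1-2,r_1]$ has distance at least $1/T$ from all $x_j$. Then $\|\cQ(r)-\cQ(r_1)\|\le C\Theta T$. Thus w.o.p.\ $\|\cQ(r)\|\le w/2$ for all such $r$, and by additivity of inertia $H$ and $M$ have equally many eigenvalues above $r$. There are at most $16\Theta$ points $x_j$ in $[x_1-2,r_1]$. With interlacing we obtain the sticking of eigenvalues (compare \cite{KY}): w.o.p.,
\begin{equation}\label{stick}
0\le x_j(H)-x_j\le\Gamma^C/T\qquad\text{whenever }x_j(H)\ge x_1-1 .
\end{equation}

Next,
\[
\cG_H(r_1)=\begin{pmatrix}0&0\\0&\cG\end{pmatrix}+N^{1/3}\binom1{\cG Y}\big(\bw-\cQ(r_1)\big)^{-1}\binom1{\cG Y}^*,\qquad\|\cG Y\|^2\le N^{1/3}\Theta .
\]
For an index $a$ of the block $B$ this gives $\|\cG_H(r_1)\be_a\|^2\le\Gamma^CN/w^2$ w.o.p. Let $\Pi$ be the projection onto the indices of $M$, and let $v_j$ be the eigenvectors of $H$. It follows that w.o.p.
\begin{equation}\label{mass}
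\|(1-\Pi)v_j\|^2\le\Gamma^CN^{-1/3}w^{-2}\le\Gamma^Cw^{-3}\qquad\text{whenever }x_j(H)\ge x_1-2 .
\end{equation}
In case (I) and for an index $a$ of $M$, the same formula and $y^2N^{1/3}\le w$ give, w.o.p., $\cG_H(r_1)_{aa}\le\Gamma^C$ and $N^{-2/3}\|\cG_H(r_1)\be_a\|^2\le\Gamma^C/w$. By Lemma~\ref{lem:der}, the derivatives in the entries of $M$ satisfy
\begin{equation}\label{derH}
\partial^\alpha\xi_T(H)\prec1/w,\qquad1\le|\alpha|\le4 .
\end{equation}

\subsection{Proof of \eqref{shift}}
Let $\Omega_T:=\{\gamma\ge\Gamma/T\}$. By \eqref{rep}, $\P(\Omega_T^c)\prec T^{-2}$ and $\E[\gamma^{-2};\Omega_T]\prec1$. Put $\mathcal V:=\sum_{j\ge2}(x_1-x_j)^{-1}-N^{1/3}$. We first prove the loop equation
\begin{equation}\label{loop}
\E\big[\beta^{-1}f''(x_1)+\mathcal Vf'(x_1);\,\Omega_T\big]\prec s_0^2w^{-1/2}.
\end{equation}

In case (II), the logarithmic derivative in $x_1$ of the eigenvalue density is $\beta(\mathcal V-N^{-1/3}x_1/2)$. Integrate it by parts against $f'(x_1)\min\{1,T\gamma/\Gamma\}$. Since $\mathcal V\prec1+1/\gamma$, the integrand on $\Omega_T^c$ is $O_\prec(s_0^2T)$. This gives \eqref{loop}.

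In case (I), Lemmas~\ref{lem:comp} and \ref{lem:rig} give $N^{-1/3}\E\mathcal Lf(\xi_T(M))\prec s_0N^{-1/6}$. On spectral functions, $\mathcal L$ is the generator of Dyson Brownian motion. With $p_i:=\ee^{T(x_i-\xi_T)}$ we thus have
\[
N^{-1/3}\mathcal Lf(\xi_T)=\frac{f''(\xi_T)}\beta\sum_ip_i^2+f'(\xi_T)\Big[\frac T\beta\sum_ip_i(1-p_i)+\sum_{i<j}\frac{p_i-p_j}{x_i-x_j}-N^{1/3}-\frac{\sum_ip_ix_i}{2N^{1/3}}\Big].
\]
Each difference quotient lies in $[0,Tp_i]$. On $\Omega_T$ we have $p_j\le\ee^{-\Gamma}$ for $j\ge2$, so the right side equals $\beta^{-1}f''(x_1)+\mathcal Vf'(x_1)+O_\prec(s_0N^{-1/3})$. On the whole space it is $O_\prec(s_0^2T)$. To see this, split the sum over pairs into three parts. There are $O_\prec(1)$ pairs with $x_j\ge x_1-2$. The pairs with $x_i<x_1-1$ are exponentially small. The remaining pairs sum to $N^{1/3}+O_\prec(1)$ by \eqref{rig}. This proves \eqref{loop}.

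We turn to $d:=\xi(H)-x_1$. Let $A:=\bw^{-1}$, $g:=g_1$ and $\cZ(r):=\cQ(r)-gg^*/(r-x_1)$. By \eqref{stick}, the event $\Omega_T^c$ contributes $O_\prec(s_0T^{-3})$ to the difference of the two expectations in \eqref{shift}. For $r\in[x_1,r_1]$,
\[
\|\cZ(r)\|\le\Lambda,\qquad\|\cZ'(r)\|\le C\Lambda^2,\qquad\Lambda:=\|\cQ(r_1)\|+C\Theta(1+1/\gamma).
\]
By \eqref{Qb}, $\E[\Lambda^2;\Omega_T]\prec1$, and w.o.p.\ $\Lambda\le w/2$ on $\Omega_T$. In that case \eqref{crit} gives $d=g^*(\bw-\cZ(x_1+d))^{-1}g$. Hence $d\le2|g|^2/w$, and w.o.p.\ on $\Omega_T$,
\[
f(x_1+d)=f+f'\cdot\big(g^*Ag+g^*A\cZ(x_1)Ag\big)+\tfrac12f''\cdot(g^*Ag)^2+O\big(\Gamma^Cs_0^3w^{-3}\Lambda^2\big),
\]
where $f,f',f''$ are evaluated at $x_1$.

We now average over $Y$. If $Y$ is Gaussian, the $g_j$ are independent standard Gaussian vectors, and
\[
\E_Yg^*Ag=\Tr A,\qquad\E_Y(g^*Ag)^2=(\Tr A)^2+\frac2\beta\Tr A^2,\qquad\E_Y|g^*Ag_j|^2=\Tr A^2\quad(j\ge2).
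\]
In case (I) the last two identities acquire a fourth cumulant term. Its size is
\[
O_\prec\Big(w^{-2}\sum_a|u_1(a)|^2|u_j(a)|^2\Big)=O_\prec(w^{-2}N^{-1}),
\]
with $j=1$ for the second identity. Since $\sum_{j\ge2}(x_1-x_j)^{-1}\prec N^{1/3}$ on $\Omega_T$, these terms are negligible. We obtain
\[
\E f(x_1+d)-\E f(x_1+\Tr A)=\Tr A^2\;\E\big[\beta^{-1}f''+\mathcal Vf';\,\Omega_T\big]+O_\prec\big(s_0^3w^{-9/4}\big).
\]
Together with \eqref{loop}, this proves \eqref{shift} for small $\epsilon$.\qed

\subsection{Proof of \eqref{smooth}}
Let $\hat\xi:=\xi_T(H)$ in case (I) and $\hat\xi:=\xi(H)$ in case (II). For $s_0\le s\le w^3$ put
\[
\psi:=f_{2s,r}-f_{s,r},\qquad\sigma:=s_0^{1/4}/s,\qquad t:=\sigma^2N^{-1/3}\le s_0^{1/2}s^{-2}w^{-1}.
\]
In case (I) we allow one entry of $M$ to be pinned.

\emph{Step 1: matrices with a Gaussian component.} Suppose that $M$ contains an independent summand $\sqrt t\,W_n$. This is always so in case (II). We claim that
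\begin{equation}\label{ibp}
\E\psi(\hat\xi)\prec w^{-3}.
\end{equation}
Condition on everything except this summand. Then $\mathcal X:=N^{2/3}(H-2)$ is a constant plus $\sqrt{2/\beta}\,\sigma$ times a standard Gaussian vector in the space of self-adjoint matrices supported on the block $M$, equipped with the Hilbert--Schmidt norm. Let $D$ be the gradient in this Gaussian space and $D^*$ its adjoint. Take $\vartheta\in C_c^\infty(\R)$ with $0\le\vartheta\le1$ and $\vartheta=1$ on $[-1,1]$, and consider the vector field
\[
U:=\Pi\,\vartheta(\mathcal X/\Gamma^{C_1})\,\Pi .
\]

The $l$-th derivative of $\mathcal X\mapsto(\mathcal X-z)^{-1}$ has Hilbert--Schmidt norm at most $l!\,\|(\mathcal X-z)^{-1}\|_{\rm HS}^{l+1}$. By \eqref{rig} and interlacing, $\|(\mathcal X-\ii)^{-1}\|_{\rm HS}\prec1$. Since $\sigma\le1$, the Helffer--Sj\"ostrand formula gives $\|D^lU\|_{\rm HS}\prec1$ for $0\le l\le m$. By Meyer's inequalities \cite[Proposition 1.5.7]{Nu}, $D^*$ maps vector fields with $l+1$ derivatives in $L^p$ to functions with $l$ derivatives in $L^p$, for $1<p<\infty$, with a norm independent of the dimension. Hence the variables defined by $\Upsilon_0:=1$ and $\Upsilon_{l+1}:=D^*(\Upsilon_lU)$ satisfy $\Upsilon_l\prec1$ for $l\le m$.

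The derivative of $\hat\xi$, as a function of $\mathcal X$, in the direction $U$ is $\mathcal D=\sum_jp_j\,v_j^*Uv_j\in[0,1]$. Here $p_j=\ee^{T(x_j(H)-\hat\xi)}$ in case (I), and $p_j=\one_{j=1}$ in case (II), where $\hat\xi$ is Lipschitz. For $C_1$ large, w.o.p.\ $\vartheta(\mathcal X/\Gamma^{C_1})v_j=v_j$ for all $j$ in \eqref{mass}. For these $j$ we have $1-v_j^*Uv_j\le2\|(1-\Pi)v_j\|^2$. The other $j$ carry an exponentially small total weight. Therefore $1-\mathcal D\prec w^{-3}$.

With $\Psi$ from \eqref{prim}, Gaussian integration by parts gives
\[
\E\big[\Psi^{(m-l)}(\hat\xi)\Upsilon_l\big]=\frac{\sqrt{\beta/2}}\sigma\,\E\big[\Psi^{(m-l-1)}(\hat\xi)\Upsilon_{l+1}\big]+O_\prec(s^{-l}w^{-3}),\qquad0\le l<m .
\]
Since $s\sigma\ge1$ and $(s\sigma)^{-m}=w^{-3}$, iteration proves \eqref{ibp}.

\emph{Step 2: inserting the Gaussian component in case (I).} Replace each random off-diagonal entry $h$ of $M$ by
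\[
h':=\tau h+\sqrt t\,W_e ,
\]
where $W_e$ is the corresponding entry of $W_n$, and the independent multiplier $\tau$ equals $(1-t)^{-1}$ with probability $(1-t)^3$ and $0$ otherwise. To the diagonal and pinned entries just add $\sqrt t\,W_e$. The new matrix, and all hybrids between it and $M$, are mixtures of pinned matrices for a larger $K'$. Step 1 applies to the new matrix.

Exchange the entries one at a time, and let $\phi(x)$ be the expectation of $\psi(\hat\xi)$ with the current entry set to $x$. Let $\mathsf Q(\ell)\ge\ell$ be a bound for $\sup_r\P(|\hat\xi-r|\le\ell)$ that is valid for all hybrids with one further entry pinned. By \eqref{derH}, the derivatives of $\phi$ of order one to four are bounded by a number
\[
\mathsf b\prec\big(s/w+(s/w)^4\big)\,\mathsf Q(1/s).
\]
A diagonal or pinned entry contributes $O(\mathsf bt/N)$.

For an off-diagonal entry, note that $\E\tau^2=1-t$ and $\E\tau^3=1$. Hence the moments of $h$ and $h'$ up to order three differ by $O_\prec(tN^{-2})$. Let $\rho$ be the remainder of the cubic Taylor polynomial of $\phi$ at $0$, so that $|\nabla^l\rho(x)|\le C\mathsf b|x|^{4-l}$. Then
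\begin{align*}
|\E\rho(h')-\E\rho(\tau h)|&\le C\mathsf bt\,\E\big[|W_e|^2(|h|^2+|W_e|^2)\big],\\
|\E\rho(\tau h)-\E\rho(h)|&=\big|\E\big[(1-t)^3\rho(h/(1-t))-\rho(h)\big]\big|\le C\mathsf bt\,\E|h|^4 .
\end{align*}
Thus the entry contributes $O_\prec(\mathsf btN^{-2})$, and the total cost is $O_\prec(\mathsf bt)$. With Step 1,
\begin{equation}\label{piece}
\E\psi(\hat\xi)\prec w^{-3}+s_0^{1/2}\big(w^{-2}s^{-1}+w^{-5}s^2\,\mathsf Q(1/s)\big).
\end{equation}

\emph{Step 3: summation over scales.} Let $\mathsf F$ be the distribution function of $\hat\xi$. For $s_1\ge s_0$ we have
\begin{equation}\label{unsm}
\|\mathsf F-\mathsf F*\kappa_{s_0}\|_\infty\le\|\mathsf F*\kappa_{s_1}-\mathsf F*\kappa_{s_0}\|_\infty+Cs_0^2/s_1+Cs_0^{-m}.
\end{equation}
Indeed, let $\nu$ be a fixed smooth probability density, rescaled to have support in $[-s_0/s_1,s_0/s_1]$. Then $\|\nu*\kappa_{s_1}-\nu\|_{L^1}\le Cs_0^{-m}$. By monotonicity, $\mathsf F(r)$ lies between the values $\mathsf F*\nu(r\pm s_0/s_1)$. Finally, $\mathsf F*\kappa_{s_0}$ is $Cs_0$-Lipschitz. These three facts give \eqref{unsm}.

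We always take $s_1/s_0$ to be a power of two, so that $\mathsf F*\kappa_{s_1}-\mathsf F*\kappa_{s_0}$ is a sum of $O(\log w)$ terms $\E\psi(\hat\xi)$. In case (II), \eqref{ibp} and $s_1\asymp w^{21/10}$ now give \eqref{smooth}.

In case (I), first use \eqref{piece} with $\mathsf Q=1$, and take $s_1\asymp w^{3/2}$. The left side of \eqref{unsm} is then $O_\prec(s_0^2w^{-3/2})$. This holds whenever $M$ has at most one pinned entry. For $M\in\cW$ we may therefore use \eqref{piece} again, with $\mathsf Q(\ell)\prec s_0\ell+s_0^2w^{-3/2}$ and $s_1\asymp w^{21/10}$. The result is
\[
\|\mathsf F-\mathsf F*\kappa_{s_0}\|_\infty\prec w^{-2}s_0^{-1/2}+s_0^{5/2}w^{-23/10}+s_0^2w^{-21/10}\le3w^{-2-1/200}.
\]

It remains to replace $\xi_T(H)$ by $\xi(H)$. By \eqref{soft}, they differ by at most $(\log N)/T$, and by less than $w^{-3}$ unless $x_1(H)-x_2(H)\le3(\log N)/T$. By \eqref{stick} and \eqref{rep},
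\[
\E\big[\xi_T(H)-\xi(H)\big]\prec T^{-3},\qquad\P\big(\xi(H)\le r,\ \xi_T(H)>r+w^{-3}\big)\prec T^{-3}.
\]
Since $T^{-3}=w^{-9/4}$, this completes the proof.\qed

\section{Proofs of Proposition \ref{prop:cond} and Lemma \ref{lem:K}}\label{sec:cond}

\subsection{The contribution of the small entries}
Let $M\in\cW$ have cut entries $h_e$. With sums over the positions of $M$, put
\[
a_e:=\E J_e(h_e)-\E J_e(W_e),\quad v_e:=\E J_e(h_e)^2-\E J_e(W_e)^2,\quad a(M):=\sum_ea_e,\quad v(M):=\sum_ev_e .
\]
Let $\omega_e:=N^{-2}$ off the diagonal and $\omega_e:=N^{-1}$ on it. Then $a_e\prec N^{-1/3}\omega_e$, and both terms of $v_e$ are $O_\prec(N^{-2/3}\omega_e)$.

\begin{lemma}\label{lem:lind}
If the size $n$ of $M$ is even, then for $r\ge r_0$,
\[
\P\big(\xi(M)+N^{-1/3}(N-n+b_\beta)-a(M)\le r\big)=F(r)+N^{-2/3}\cE(r)+\tfrac12v(M)F''(r)+O\big(N^{-(2+c_0)/3}\big).
\]
\end{lemma}

\begin{proof}
Let $s:=(N^{1/3}/4)^{1/100}$, $T:=N^{1/4}$ and $f(x):=f_{s,r}(x+N^{-1/3}(N-n+b_\beta))$. By \eqref{soft} and \eqref{rep}, exchanging $\xi$ and $\xi_T$ in the expectation of a translate of $f$ costs $O_\prec(sN^{-3/4})$ for any pinned matrix.

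Pass from $W_n$ to $M$ one entry at a time. Consider the step at $e$. Let $M'$ be the current hybrid, and let $a'$ be the sum of the $a_{e'}$ over the earlier steps. Define
\[
\phi(x):=\E f\big(\xi_T(M'^{\,e\to x})-a'\big),\qquad q(u):=\E f\big(\xi_T(M'^{\,e\to0})-a'+u\big),\qquad\rho:=\phi-q\circ J_e .
\]
Apply Corollary~\ref{cor:border} with $w=N^{1/3}/4$, taking for $B$ the $R\in\{1,2\}$ rows that contain $e$. For $|x|\le1/\Gamma$ we have $\Tr\bw^{-1}=N^{-1/3}R+J_e(x)$. Using \eqref{shift} at $x$, and at $0$ with a translate of $f$, we find $\rho(x)=O(N^{-11/15})$.

The derivatives of $\rho$ of order $124$ are $O(1)$ by Lemma~\ref{lem:rig}. On a ball of radius at least $\eta$ we have the interpolation inequality
\[
\|\nabla^l\rho\|_\infty\le C\big(\eta^{-l}\|\rho\|_\infty+\eta^{124-l}\|\nabla^{124}\rho\|_\infty\big).
\]
With $\eta=N^{-1/120}$ it gives $\|\nabla^l\rho\|_\infty=O(N^{-7/10})$ for $l\le4$. Off the diagonal $q\circ J_e$ is even, so $\nabla^3\rho(0)=\nabla^3\phi(0)\prec sN^{-4/3}$ by Lemma~\ref{lem:comp}. Expanding as in the proof of that lemma, we get $\E\rho(h_e)-\E\rho(W_e)\prec N^{-7/10}\omega_e$. Since $|J_e|\le N^{-1/3}$, a second order expansion of $q$ gives
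\[
\E\phi(h_e)-\E\phi(W_e)=a_eq'(0)+\tfrac12v_eq''(0)+O_\prec(N^{-7/10}\omega_e).
\]

Next replace $a'$ by $a'+a_e$. Setting one entry to zero changes $\xi_T$ by $O_\prec(N^{-5/6})$ in $L^1$. Hence this replacement changes the expectation by $-a_eq'(0)+O_\prec(N^{-1}\omega_e)$, which cancels the first order term. By Lemma~\ref{lem:comp}, \eqref{soft} and \eqref{G3}, we have $q''(0)=F''(r)+O_\prec(s^3N^{-1/4})$. Summing over $e$,
\[
\E f\big(\xi(M)-a(M)\big)=\E f(\xi(W_n))+\tfrac12v(M)F''(r)+O_\prec(N^{-7/10}).
\]
On the left use \eqref{smooth} with $R=0$. On the right use \eqref{G2}, $F*\kappa_s=F+O(s^{-m})$ and $\cE*\kappa_s=\cE+O(1/s)$.
\end{proof}

\subsection{Nearly critical entries}
We return to the notation of Section~\ref{sec:main} and condition on $\cF$, assuming $\Omega$. The entries outside $\cB$ are then independent and cut. Take for the block $B$ the rows that meet $\cB$, together with one more row if this is needed to make the size $n=N-R$ of $M$ even. Let $V$ be formed by the entries in $\cB$. Its nonzero eigenvalues are $\pm\theta_e$ for off-diagonal $e\in\cB$ and $\theta_e$ for diagonal $e\in\cB$. Let $\bw_1$ be the $k\times k$ diagonal matrix of those $w_e$ with $\theta_e>1/2$.

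\begin{lemma}\label{lem:critical}
Let $k\ge1$, $\ell:=N^{-1/100}$ and $r_0\le r\le\Gamma$. Then
\[
\P\big(\xi(\cH(\bw_1-3\ell))<r\big)-C\ell\le\P(\xi(H)<r\mid\cF)\le\P\big(\xi(\cH(\bw_1+3\ell))<r\big)+C\ell .
\]
\end{lemma}

\begin{proof}
Let $T:=N^{1/4}$ and $\cG:=\cG_M(r)$, and define $\cQ=\cQ(r)$ by \eqref{Q}. Each of the following reductions costs $O(\ell)$.
\begin{itemize}
\item The entries of $Y$ are $N^{-1/20}$-truncated, by Lemma~\ref{lem:trunc}.
\item $N^{1/3}\|B-V\|\le\ell$, by Chebyshev's inequality.
\item $x_1\notin[r-3\ell,r]$, by \eqref{G3} and Lemma~\ref{lem:comp} applied to a bump function of $\xi_T$.
\item $\|\cQ\|\le\ell^{-2}$ if $x_1\le r-\ell$. Indeed, $\E[\|\cQ\|^2;x_1\le r-\ell]\prec\ell^{-2}$, as in \eqref{Qb}.
\end{itemize}
Let $P$ be the isometry onto the eigenvectors of $V$ with eigenvalues above $1/2$. On the orthogonal complement, $N^{1/3}(1-V)\ge N^{1/3}/2$, which is much larger than $\ell^{-5}$. A second Schur complement therefore gives
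\begin{equation}\label{sand}
P^*\cQ P<\bw_1-2\ell\quad\Longrightarrow\quad\cQ<N^{1/3}(1-B)\quad\Longrightarrow\quad P^*\cQ P<\bw_1+\ell .
\end{equation}
By mollification, choose a function $\Psi$ on $k\times k$ matrices with $\one(Q<-\ell)\le\Psi(Q)\le\one(Q<0)$ and $\nabla^l\Psi\prec\ell^{-l}$ for $l\le9$. With $\chi$ as in Section~\ref{sec:main}, put
\[
\Phi_{\mathbf u}(M,Y):=\chi\Big(\frac{r-\xi_T(M)}\ell-1\Big)\,\Psi(P^*\cQ P-\mathbf u).
\]
The first factor vanishes unless $x_1\le r-\ell$, and it equals $1$ if $x_1\le r-3\ell$. By \eqref{crit} and \eqref{sand}, the conditional probability lies between $\E\Phi_{\bw_1-2\ell}-C\ell$ and $\E\Phi_{\bw_1+2\ell}+C\ell$. For Gaussian $M$ and $Y$, the matrix $YP$ is Gaussian, and \eqref{crit} gives
\[
\P\big(\xi(\cH(\mathbf u-\ell))<r\big)-C\ell\le\E\Phi_{\mathbf u}\le\P\big(\xi(\cH(\mathbf u))<r\big).
\]
It thus suffices to show that making $Y$ and $M$ Gaussian changes $\E\Phi_{\mathbf u}$ by $O(\ell)$.

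First exchange the entries of $Y$, conditionally on $M$. Let $Y^0$ be the current hybrid with the entry under consideration, in row $a$, set to zero. Giving this entry the value $x$ adds to $\cQ$ a real-linear term of norm at most $2|x|\Lambda$, where $\Lambda:=N^{1/3}\|\be_a^*\cG Y^0\|$, and a quadratic term of norm $N^{1/3}\cG_{aa}|x|^2$. By \eqref{res}, $\cG_{aa}\prec1$ and $\E_Y\Lambda^4\prec\ell^{-4}$. The terms of degree at most two in $x$ have the same expectation for both laws. The remainder is
\[
O_\prec\big(\ell^{-3}\big(|x|^3\Lambda^3+N^{1/3}|x|^3\Lambda+N^{2/3}|x|^4\big)\big).
\]
Summed over the $nR$ entries, its expectation is $O_\prec(\ell^{-6}N^{-1/6})=O(\ell)$.

Now let $Y$ be Gaussian. Then $\E_Y\Phi_{\mathbf u}$ is a smooth spectral function of $M$. Each term of a derivative of $\cQ$ in the entries of $M$ is $N^{1/3}(Y^*\cG\be_a)(\be_b^*\cG Y)$ times entries of $\cG$. By \eqref{res} it is $O_\prec(N^{-1/3}\ell^{-2})$. Hence $\|\E_Y\Phi_{\mathbf u}\|_*\prec N^{-1/3}\ell^{-3}$, and Lemma~\ref{lem:comp} finishes the proof.
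\end{proof}

\subsection{The conditional law}

\begin{proof}[Proof of Proposition \ref{prop:cond}]
Part (ii) follows from Lemma~\ref{lem:critical}, \eqref{G4} and $\mu_N=o(1)$, by passing to subsequences along which $w$ and $r$ converge. We turn to (i).

\emph{Case 1: $w\ge N^{1/300}$.} Here $N^{-1/3}\Tr(1-V)^{-1}=N^{-1/3}R+\sum_{e\in\cB}J_e$, and $|Z|\le1$ by \eqref{muZ}. For the $N\times N$ Gaussian matrix, direct computation gives
\[
\sum_e\E J_e(W_e)=N^{-1/3}\Big(N+\frac4\beta\Big)+O(N^{-4/3}),\qquad\sum_e\E J_e(W_e)^2=\Big(2+\frac6\beta\Big)N^{-2/3}+O(N^{-5/3}).
\]
The positions outside $M$ have total weight $\sum\omega_e\prec1/N$. Removing the normalization $1/\P(e\notin\cB)$ from the cut laws changes $a(M)$ and $v(M)$ by $O_\prec(N^{-4/3})$. By \eqref{deltaL} we conclude that
\[
a(M)-N^{-1/3}b_\beta+\sum_{e\in\cB}J_e=\mu_N+Z+O(N^{-1}),\qquad v(M)=v-\Big(2+\frac6\beta\Big)N^{-2/3}+O(N^{-1}).
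\]
Corollary~\ref{cor:border} with parameter $w/2$ and Lemma~\ref{lem:lind} now give
\[
\P(\xi_*\le r\mid\cF)=\widetilde F*\kappa_{s_0}(r-Z)+O(w^{-2-c_0}),\qquad s_0=(w/2)^{1/100}.
\]
Since $\widetilde F*\kappa_{s_0}=\widetilde F+O(s_0^{-m}+N^{-2/3}/s_0)$, the claim follows.

\emph{Case 2: $w<N^{1/300}$.} The claim is trivial if $w$ is below a large constant or if $k>w^\epsilon$. Otherwise the matrices $\cH(\bw_1\pm3\ell)$ are bordered matrices of type (II) with parameter $w/2$. By Proposition~\ref{prop:border} and \eqref{G3}, their distribution functions equal
\begin{equation}\label{gshift}
F(r-\Tr\bw_1^{-1})+O(w^{-2-c_0}+\ell),\qquad r\ge r_0 .
\end{equation}
We have $\ell\le w^{-3}$ and $\widetilde F=F+O(\ell)$, and $\Tr\bw_1^{-1}=\mu_N+Z+O(\ell)$ by \eqref{muZ}. Since $F$ is continuous, strict and weak inequalities need not be distinguished. Lemma~\ref{lem:critical} thus proves the claim for $r\le N^\epsilon/2$. For larger $r$ it follows by monotonicity.
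\end{proof}

\subsection{The kernel $\cK_w$}

\begin{proof}[Proof of Lemma \ref{lem:K}]
Take $k=1$ in \eqref{gshift} and let $N\to\infty$. By \eqref{G4}, $F_w(r)=F(r-1/w)+O(w^{-2-c_0})$ for $w\ge1$. This is the first claim.

Let $\xi^{(w)}$ and $\xi^{(\infty)}$ have the laws $F_w$ and $F$, and write $\chi_r:=\chi(\cdot-r)$. Then
\begin{equation}\label{Ir}
j(w)^2I_r(\cK_w)=\E\chi_r(\xi^{(w)})-\E\chi_r(\xi^{(\infty)})-j(w)\,\E\chi_r'(\xi^{(\infty)}).
\end{equation}
Since $\cK_w\le\cK_1$ for $w\le1$, it suffices to prove \eqref{K1} for $w\ge1$. Consider $H=\cH(w)$, with $d$, $g$ and $\cZ$ as in the proof of \eqref{shift}. By \eqref{G1}, the variable $\zeta:=|\cZ(x_1+1)|$ is bounded in every $L^p$, uniformly in $N$. The function $\cZ$ is decreasing on $(x_1,\infty)$, so \eqref{crit} implies
\[
d\ge d_-:=\min\Big\{1,\frac{|g|^2}{w+\zeta}\Big\},\qquad\big\|d_--|g|^2/w\big\|_{L^p}+\|d_-^2\|_{L^p}\le C_pw^{-2}.
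\]
By monotonicity and Taylor's formula,
\[
\chi_r(x_1+d)\ge\chi_r(x_1)+\chi_r'(x_1)\,d_--Cd_-^2\,\one(x_1>r-1).
\]
Take expectations, use that $g$ is independent of $x_1$, apply H\"older's inequality, and let $N\to\infty$. The right side of \eqref{Ir} is then at least $-Cw^{-2}(1-F(r-1))^{19/20}$. Since $\frac23\cdot\frac{19}{20}>0.6$, this proves \eqref{K1}.

For \eqref{K2}, insert $\varphi(x)=\sqrt{2a}\,\ee^{-ax}$ with $a=\sqrt r$ in \eqref{var}. The expression in braces is Gaussian with mean $2aw_0+a^2+1/(2a)$ and variance $4a/\beta$ when $w=w_0$. Hence, for $w\le w_0$,
\[
\E\chi_r(\xi^{(w)})\ge1-F_{w_0}(r+1)\ge\exp\big(-(\beta/2+o(1))r^{3/2}\big),\qquad r\to\infty .
\]
The other two terms in \eqref{Ir} are $O(1-F(r))$, and $j(w)\le1$. This proves \eqref{K2}.
\end{proof}

\section*{Appendix}

\begin{proof}[Proof of Proposition \ref{prop:gauss} for the GOE]
Let $\phi_l$ be the normalized Hermite functions with Gaussian factor $\ee^{-x^2/4}$, and let $N$ be even. The eigenvalues of $\sqrt NW_N$ form a Pfaffian process; see \cite[Section 3.9]{AGZ} and \cite[Chapter 6]{Fo}. Up to signs, the entries of its $2\times2$ kernel are
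\[
\partial_yS(x,y),\qquad S(x,y),\qquad S(y,x),\qquad\int_y^xS(t,y)\dd t-\tfrac12\operatorname{sgn}(x-y),
\]
where
\[
S(x,y)=\sum_{l<N}\phi_l(x)\phi_l(y)+\frac{\sqrt N}2\,\phi_{N-1}(x)\int_0^y\phi_N(t)\dd t .
\]
The one-point density is $S(x,x)$. Put $\phi:=\phi_{N-1}$. The Christoffel--Darboux formula and $\sqrt N\phi_N=x\phi/2-\phi'$ give
\[
S(x,y)=\frac{\phi(x)\phi'(y)-\phi'(x)\phi(y)}{x-y}+\frac14\phi(x)\int_0^yt\phi(t)\dd t .
\]

Let $\nu:=N-1/2$, $h:=\nu^{-2/3}/4$ and $\varphi(x):=\nu^{1/12}\phi(2\sqrt\nu+\nu^{-1/6}x)$. Then $\varphi''=(x+hx^2)\varphi$, and the rescaled kernel is
\[
\int_0^\infty\big(1+h(x+y+2t)\big)\varphi(x+t)\varphi(y+t)\dd t+\frac12\varphi(x)\Big(c_N-\int_y^\infty(1+2ht)\varphi(t)\dd t\Big).
\]
Here $c_N=\nu^{-1/4}\sqrt N\int_0^\infty\phi_N$. Since $\int_0^\infty\phi_N=(\pi/2)^{1/4}2^{-N/2}\binom N{N/2}^{1/2}$, we have $c_N=1+O(1/N)$. The expansion of the Hermite functions at the turning point \cite[Section 1.4 and Part III]{Bor} states that
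\[
\varphi=\mathrm{Ai}+hp+O(h^2\ee^{-x}),\qquad x\ge r_0 .
\]
It may be differentiated, and $p$ is a combination of $\mathrm{Ai}$ and $\mathrm{Ai}'$ with polynomial coefficients. The differential equation forces $p=(x^2\mathrm{Ai}'-x\,\mathrm{Ai})/5+c\,\mathrm{Ai}$ for a constant $c$.

Consequently, each of the four entries equals its Airy limit, plus $h$ times a fixed correction, plus an error $O(1/N)$. All three parts are bounded relative to the weights $\ee^{-(x+y)/2}$, $\ee^{-x/2}$, $\ee^{-y/2}$ and $1$, respectively. The distribution function of the largest eigenvalue is $\sum_l\frac{(-1)^l}{l!}\int_{(r,\infty)^l}\rho_l$, where $\rho_l$ is a Pfaffian of size $2l$. For any kernel with these bounds, Hadamard's inequality gives $|\rho_l|\le C^ll^{l/2}\prod_i\ee^{-x_i/2}$. The series is therefore an analytic function of the kernel in the weighted norm. It equals $F+4h\cE+O(1/N)$, where $4\cE$ is its first variation in the direction of the correction. The same bound shows that $\cE$ is bounded and Lipschitz on $[r_0,\infty)$. Passing from $\nu$ to the normalization of Proposition~\ref{prop:gauss} costs $O(1/N)$.

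For the limit kernel and the correction, the weight $\ee^{-x/2}$ may be replaced by $\exp(-0.6x^{3/2})$ when $x\ge0$. Hence the terms with $l\ge2$ contribute $O(\exp(-r^{3/2}))$ to $\cE$ and to $F'$. The term $l=1$ gives, as $r\to\infty$,
\[
4\cE(r)=-\frac12\int_r^\infty p(t)\dd t+O\big(\ee^{-r^{3/2}}\big)=(1+o(1))\frac{r^2}{10}\mathrm{Ai}(r),\qquad F'(r)=\Big(\frac12+o(1)\Big)\mathrm{Ai}(r).
\]
This proves the last claim.
\end{proof}

\end{document}
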